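\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf e}
\newcommand{\A}{\mathbf A}
\newcommand{\bb}{\mathbf b}
\newcommand{\bt}{\mathbf t}
\newcommand{\bS}{\mathbf S}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{Almgren's approximation theorem and an optimal height bound for stationary integral currents}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Almgren's approximation theorem for area-minimising currents holds for integral currents that are merely stationary, in every dimension and codimension and for any number of sheets. A stationary current with small excess $E$ agrees with a multi-valued Lipschitz graph outside a set of mass $O(E^{1+\gamma})$. The main step is a height bound: the current lies within distance $O(E^{1/2})$ of finitely many parallel planes.

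To prove the height bound we must exclude thin necks between the sheets. We show that the excess of an extremal counterexample concentrates on a plane of codimension two in the base, and that the deviation from this plane is harmonic. A Pohozaev inequality in the two normal directions then prevents the neck from carrying any flux.
\end{abstract}

\section{Introduction}

Almgren's regularity theory \cite{Alm} rests on an approximation theorem, later reproved by De Lellis--Spadaro \cite{DS}: an area-minimising current with small excess is a multi-valued Lipschitz graph, up to an error that is superlinear in the excess. Both proofs use comparison surfaces. We answer the question of whether stationarity alone is sufficient.

Write points of $\R^n\times\R^k$, $n\ge2$, as $(x,y)$, let $\pi(x,y)=x$, and let $B\subset\R^n$ be an open ball. By a \emph{stationary current of degree $Q\ge1$ over $B$} we mean an integral $n$-current $T$ in $\pi^{-1}(B)$, with no boundary there, such that $\pi_\sharp T=Q\llbracket B\rrbracket$ and the associated varifold is stationary. Its \emph{excess measure} and its \emph{excess} are
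\[\e=\pi_\sharp\|T\|-Q\Lc^n\ge0,\qquad E=\e(B)/|B|.\]
The positive constants $\eps_0,\gamma,C$ below depend only on $n,k,Q$. For $Q$-valued maps and their graphs we follow \cite{DS}.

\begin{thm}[strong Lipschitz approximation]\label{approx}
Let $T$ be a stationary current of degree $Q$ over $B_4$ with $E\le\eps_0$. There are a map $u:B_1\to\mathcal A_Q(\R^k)$ with $\mathrm{Lip}(u)\le CE^\gamma$ and a closed set $K\subset B_1$ such that $T$ equals the graph of $u$ over $K$,
\[|B_1\setminus K|+\|T\|\big(\pi^{-1}(B_1\setminus K)\big)\le CE^{1+\gamma},\]
and $\big|\e(U)-\frac12\int_U|Du|^2\big|\le CE^{1+\gamma}$ for every Borel set $U\subset B_1$.
\end{thm}

As in the minimising case, this goes together with a higher integrability estimate:

\begin{thm}[strong excess estimate]\label{excess}
For $T$ as in Theorem \ref{approx} and every Borel set $U\subset B_1$, we have $\e(U)\le CE\,(E+|U|)^\gamma$.
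\end{thm}

\begin{rem}
Neither statement holds for stationary varifolds with small unoriented tilt-excess, as catenoids show \cite{BDD}. The two ends of a catenoid have opposite orientations, so its degree is $0$.
\end{rem}

For stationary varifolds there is a weaker approximation, with an error that is not superlinear, due to Almgren \cite{Alm} and Brakke \cite{Bra}; see also Menne \cite{Men} and Brena--Decio--De Lellis \cite{BDD}. The closest work to ours is by Hirsch--Spolaor. They proved higher integrability for two-dimensional Dirichlet-stationary multi-valued maps \cite{HS1}, and obtained estimates of this type in their studies of stationary two-valued Lipschitz graphs \cite{HS2} and of stationary hypercurrents of multiplicity two \cite{HS3}. Varifolds near planes of multiplicity two were analysed by Becker-Kahn--Minter--Wickramasekera \cite{BMW}. The recent preprints \cite{OA} bound the singular set of any stationary integral varifold; we do not use them. Here no graph structure is assumed, and $n,k,Q$ are arbitrary.

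We deduce Theorems \ref{approx} and \ref{excess} from the following bound.

\begin{thm}[height bound]\label{height}
For $T$ as in Theorem \ref{approx} there are $y_1,\dots,y_Q\in\R^k$ such that, for every $x\in B_1$, the fibre $\{y:(x,y)\in\spt T\}$ has Hausdorff distance at most $CE^{1/2}$ from $\{y_1,\dots,y_Q\}$.
\end{thm}

\begin{rem}
Tilted planes show that the exponent $\frac12$ is optimal. For stationary varifolds it is known when there is a point of density $Q$. In general the bound is $E^{1/n}$ up to a logarithm, and catenoids show that the exponent $\frac1n$ cannot be improved \cite{BDD,Men}.
\end{rem}

There are many minimal submanifolds at bounded distance from a plane; see Colding--Minicozzi \cite{CM}. Unless they are flat, their sheets cannot all have the same orientation:

\begin{cor}[Bernstein-type theorem]\label{bernstein}
Let $T$ be a stationary current of degree $Q$ over every ball of $\R^n$. If $\e(B_R)=o(R^n)$ and $\sup_{\spt T\cap\pi^{-1}(B_R)}|y|=o(R^\gamma)$ as $R\to\infty$, then $T$ is a sum of parallel planes.
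\end{cor}

\noindent\textbf{Part \ref{partI}: regions of definite tilt.} For the Dirichlet energy, stationarity makes $r^{2-n}\int_{B_r}|Du|^2$ monotone. The corresponding formula for $\e$ has an error term that has no sign when $n,k\ge3$. The next theorem shows that this term disappears in blow-up limits. We write $M\e$ for the centred maximal function of $\e$.

\begin{thm}[large tilt carries little excess]\label{weak}
Let $n\ge3$, and let $T_j$ be stationary currents of degree $Q$ over $B_4$ with $E_j\to0$. Then $\e_j(B_1\cap\{M\e_j>\lambda\})=o(E_j)$ for every $\lambda>0$.
\end{thm}

The starting point is that dilations in \emph{two} horizontal directions always give a favourable sign (Lemma \ref{sign}). If Theorem \ref{weak} fails, a theorem of Arroyo-Rabasa--De Philippis--Hirsch--Rindler \cite{ADHR} on divergence-free measures leads to the equality case, which we exclude.

\medskip
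\noindent\textbf{Part \ref{partII}: thin necks.} Theorem \ref{weak} does not rule out a long logarithmic neck around a set of dimension $n-2$, because most of the excess of such a neck lies where the tilt is small. Say that $T$ \emph{splits} over a ball if there it is the sum of two stationary currents of positive degree with disjoint supports.

\begin{thm}[no thin necks]\label{neck}
Let $n\ge3$. There is $r_0=r_0(n)\in(0,1)$ with the following property. If $T$ is a stationary current of degree $Q$ over $B_{20}$ with $E\le\eps_0$, and $T$ does not split over $B_{r_0}$, then $y(\spt T\cap\pi^{-1}(B_1))$ has diameter at most $CE^{1/2}$.
\end{thm}

The errors in the monotonicity formula are not known to be summable along a neck, so we do not follow Almgren's frequency from scale to scale. We work instead on a single extremal ball on which the excess is small compared with the squared height. Its analysis borrows from Lin's study of defect measures \cite{Lin} and from the harmonic blow-up of De Giorgi and Allard \cite{All}. The use of a Pohozaev identity around an approximating submanifold is in the spirit of Naber--Valtorta \cite{NV}.

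\begin{rem}[the induction]
All the theorems are proved together, by induction on $Q$. From now on we assume Theorems \ref{excess} and \ref{height} for degrees less than $Q$. They then apply to both pieces whenever $T$ splits. For $Q=1$ nothing is assumed, since $T$ never splits.
\end{rem}

\part{Regions of definite tilt}\label{partI}

Put $m=n-2$. We write $D$ for the Euclidean derivative and $\nabla$ for the gradient along $T$. For $v\in\R^n$ we set $\nabla_vy=(\nabla y_l\cdot v)_{l\le k}$. At a point with a tangent plane, let $A$ be the symmetric $n\times n$ matrix given by $A(v,v)=|v^\perp|^2$. Let $b=\tr A=|\nabla y|^2$, and let $J=\sqrt{\det(I-A)}$ be the Jacobian of $\pi$. Since $0\le A\le I$,
\begin{equation}\label{alg}
\tfrac b{2n}\le1-J\le b,\qquad|2(1-J)-b|\le Cb^2,\qquad|\nabla_vy|^2\le A(v,v).
\end{equation}
By the area formula $\pi_\sharp(J\|T\|)=\vartheta\Lc^n$, where $\vartheta\ge Q$ is integer-valued. Thus
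\[\e=\pi_\sharp\big((1-J)\|T\|\big)+(\vartheta-Q)\Lc^n .\]
Define the measures
\[\A=\pi_\sharp(A\|T\|),\qquad\bb=\tr\A,\qquad\bt=\pi_\sharp(\sqrt b\,\|T\|),\qquad\bS=\e I-\A.\]
Horizontal and vertical variations give, for compactly supported $X(x)$ and $\phi(x)$,
\begin{align}
\int DX:d\bS&=0,\label{inner}\\
\int\phi\,d\bb&=-\int v\cdot\nabla_{D\phi}\,y\,d\|T\|.\label{outer}
\end{align}
In \eqref{outer}, $v$ is any $\R^k$-valued map such that $v-y$ is locally constant near $\spt T$.

We write $h(B)$ for the diameter of $y(\spt T\cap\pi^{-1}(B))$, and $h(x,r)=h(B_r(x))$. A current that splits over a ball also splits over every ball inside it. Standard facts on currents and varifolds are in \cite{Sim}.

\section{Preliminary estimates}

\begin{lem}\label{sign}
Let $N\subset\R^n$ be a $2$-plane and $P=N^\perp$. Then $k_N:=2(1-J)-\tr_NA\ge0$. If equality holds, the $N\times N$ block of $I-A$ is $J$ times the identity, and the tangent plane either contains $P$ or is orthogonal to $N$. Moreover
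\[\kappa_N:=\tr_N\bS=\pi_\sharp(k_N\|T\|)+2(\vartheta-Q)\Lc^n\ge0,\]
and the densities with respect to $\e$ satisfy $|\A_{NP}|^2\le C\kappa_N$.
\end{lem}

\begin{proof}
Let $G_N,G_P$ be the diagonal blocks of $I-A$. Fischer's inequality gives $J^2\le\det G_N\det G_P\le\det G_N$. Hence $k_N=\tr G_N-2J\ge2\sqrt{\det G_N}-2J\ge0$. Equality forces $G_N=JI$, and either $J=0$ or $G_P=I$.

The density of $\kappa_N$ is a non-negative function of $N$ with bounded second derivatives. Its squared gradient is therefore bounded by a multiple of its value, which is the last claim.
\end{proof}

Let $S$ be a relatively open and closed part of $\spt T$ over a ball $B$. By the constancy theorem $T\res S$ has an integer degree $q$, and $0\le\|T\|(S)-q|B|\le\e(B)$. The monotonicity formula then gives:
\begin{equation}\label{degree}
\text{if $S$ meets $\pi^{-1}(\tau B)$, $\tau<1$, and the excess is small in terms of $\tau$, then $q\ge1$.}
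\end{equation}

\begin{lem}\label{linked}
If $T_j$ are stationary currents of degree $Q$ over $B_4$, with $E_j\to0$, that do not split over $B_1$, then $h_j(B_3)\to0$.
\end{lem}

\begin{proof}
Translate vertically so that $\spt T_j$ meets $B_3\times\{0\}$. A subsequential varifold limit has $b=0$, so it is a locally finite union of horizontal discs. The supports converge locally in the Hausdorff sense. Thus, for small $\tau$ and large $j$, the part of $\spt T_j$ in $B_{7/2}\times\{|y|<\tau\}$ is open and closed over $B_{7/2}$. If its complement met $\pi^{-1}(B_3)$, then $T_j$ would split by \eqref{degree}.
\end{proof}

The next estimate goes back to Brakke \cite{Bra}.

\begin{lem}\label{etob}
If $T$ has small excess over $B_2$, then $\e(B_1)\le C\bb(B_2)$.
\end{lem}

\begin{proof}
Put $a=\bb(B_2)$. Take $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_{7/4}$, and let $g=\Delta^{-1}\dv\dv(\chi\A)$. By \eqref{inner}, $D\e=\dv\A$. So $\e-g$ is harmonic in $B_{7/4}$, and its gradient is $O(a)$ as a distribution. Hence $\e-g=c+O(a)$ in $B_{3/2}$ for a constant $c$.

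Let $\e',\bb'$ be the Lebesgue densities of $\e,\bb$. The weak $L^1$ Calder\'on--Zygmund estimate, applied to mollifications, shows that $c\le\e'+Ca$ on three quarters of $B_1$. Each of the inequalities $\e'<1$ and $\bb'\le Ca$ also holds on three quarters of $B_1$. Where $\e'<1$ we have $\vartheta=Q$, and so $\e'\le\bb'$. Therefore $c\le Ca$. Testing $\e=g+c+O(a)$ with a fixed cut-off completes the proof.
\end{proof}

\begin{lem}\label{step}
Let $B\subset B'\Subset B''$ be balls over which $T$ is defined, and let $P$ be an affine $m$-plane meeting $B''$. With $C$ depending on $n$, the radii and $\dist(B',\partial B'')$,
\[h(B')\le h(B)+C\int_{B''}\dist(x,P)\,d\bt+Ch(B'')\bb(B'').\]
In particular, $h(B')\le h(B)+C\bt(B'')$ if $h(B'')\le1$.
\end{lem}

\begin{proof}
Take $0\le\phi\in C_c^\infty(B'')$ equal to $1$ near $\overline{B'}$, and $\phi_0\in C^\infty_c(B)$ with the same integral. Solve $\dv X_0=\phi-\phi_0$ with $X_0\in C_c^\infty(B'';\R^n)$. Let $z(x)$ be the displacement of $x$ from $P$, so that $Dz$ is the normal projection. Set
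\[V=(2I-Dz)^{-1}X_0,\qquad X^i=X_0^i-\textstyle\sum_l\partial_l(V^iz^l-V^lz^i).\]
Then $\dv X=\phi-\phi_0$ and $|X|\le C|z|$.

For a unit vector $\xi\in\R^k$, let $u=(\xi\cdot y-a)^+$, where $a$ is the supremum of $\xi\cdot y$ on $\spt T$ over $B$. Stationarity for $uX$ gives
\[\int u\phi\,d\|T\|=\int(uA:DX-\nabla u\cdot X)\,d\|T\|.\]
Since $u$ is convex, the mean value inequality bounds its supremum over $B'$ by a multiple of the left-hand side. Apply this to $\pm\xi$ and maximise over $\xi$.
\end{proof}

\section{Proof of Theorem \ref{weak}}

Measures are extended by zero outside $B_4$. If $M\e(x)>\lambda$, there is a largest closed ball $B$ centred at $x$ with $\e(B)\ge\lambda|B|$. We call it the \emph{$\lambda$-ball} at $x$. Its radius is at most $C(E/\lambda)^{1/n}$. By maximality and the weak $L^1$ estimate, for $L\ge1$,
\begin{equation}\label{stop}
\begin{gathered}
\e(B)=\lambda|B|,\qquad\e(LB)\le\lambda|LB|,\\
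M\e\ge5^{-n}\lambda\ \text{ on }4B,\qquad|5B\cap\{M\e>L\lambda\}|\le C|B|/L.
\end{gathered}
\end{equation}
Let $r_i(x)$ be the radius of the $2^{-i}$-ball at $x$, and put
\[\ell(x,r)=\sup_{s\ge r}\frac{\bt(B_s(x))}{|B_s|},\qquad\nu_i(x)=2^i\ell(x,r_i(x))^2.\]

\begin{lem}\label{carleson}
For a suitable $i(n)$ we have $\sum_{i\ge i(n)}\int_{\{M\e>2^{-i}\}}\nu_i\,d\e\le CE$.
\end{lem}

\begin{proof}
By \eqref{stop}, the set $U_i=\{5^{-n}2^{-i}\le M\e\le C2^{-i}\}$ fills half of every $2^{-i}$-ball. On the $2^{-i}$-ball at $x$ we have $M\bt\ge2^{-n}\ell(x,r_i(x))$. So, if $\mathcal M_ig(x)$ denotes the Lebesgue average of $g$ on this ball,
\[\ell(x,r_i(x))\le C\mathcal M_i(1_{U_i}M\bt)(x).\]
Besicovitch's theorem gives $\e(\{\mathcal M_ig>s\})\le C2^{-i}\|g\|_{L^1}/s$. Interpolating with the trivial $L^\infty$ bound, we get $\int(\mathcal M_ig)^2d\e\le C2^{-i}\int g^2dx$. Hence $\int\nu_i\,d\e\le C\int_{U_i}(M\bt)^2dx$.

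The sets $U_i$ have bounded overlap, and lie in $\{M\e\le1\}$ for $i\ge i(n)$. Write $\bt=g\mathbf n$ with $\mathbf n=Q\Lc^n+\e$, so that $\int g^2d\mathbf n\le\bb(B_4)\le CE$. On $\{M\e\le1\}$, the function $M\bt$ is at most $Q+1$ times the centred maximal function of $g$ relative to $\mathbf n$. That operator is bounded on $L^2(\mathbf n)$.
\end{proof}

Suppose that Theorem \ref{weak} fails. Along a subsequence, whose index we omit, the set $H=B_1\cap\{M\e>\lambda\}$ satisfies $\e(H)\ge c_0E>0$. We may assume $\lambda\le1$. In the rest of this section, constants may depend on $c_0$, $\lambda$ and the index $i_0$ below, but not on $j$.

\subsection{Points of bounded height}

Fix a small $\tau=\tau(n,k,Q)$, and let $\rho(x)=r_{i_0}(x)$. If $x\in H$ and $T$ splits over $B_{20\rho}(x)$, then \eqref{stop} and Theorem \ref{excess} for the pieces give
\[\e(H\cap B_{5\rho}(x))\le C(n,k,Q)\,(2^{-i_0}/\lambda)^\gamma\,\e(\overline B_\rho(x)).\]
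By Vitali's lemma, such points have measure at most $c_0E/4$ if $i_0$ is large.

We may assume that $E^{-1}\int_H\nu_i\,d\e$ converges for every large $i$. The limits are summable by Lemma \ref{carleson}. Enlarging $i_0$, and letting $L=L_j\to\infty$ slowly, we find sets $G\subset H$ with $\e(G)\ge c_0E/2$ such that, for $x\in G$,
\[T\text{ does not split over }B_{20\rho}(x),\qquad\sum_{i=i_0}^{i_0+L}\nu_i(x)\le\tau .\]
We also arrange that $2^LE\to0$.

\begin{lem}\label{bounded}
For $x\in G$ and $i_0\le i\le i_0+L$, we have $h(x,r_i)\le C\rho$ and $r_i\le C2^{i/2}\rho$.
\end{lem}

\begin{proof}
Omit $x$, and put $q(r)=(h(r)+\rho)/r$. By Lemma \ref{linked}, $h(3r)\le r$ for $\rho\le r\le\frac34$, provided $i_0$ is large. Lemma \ref{step} gives
\begin{equation}\label{qstep}
q(2r)\le\tfrac12q(r)+C\ell(r).
\end{equation}
Since $\ell$ is non-increasing, $q(s)\le C(q(r)+\ell(r))$ for $r\le s\le1$. Lemma \ref{etob} and \eqref{outer} give $s^{-n}\e(B_s(x))\le C\ell(s)q(3s)$ for $\rho\le s\le\frac14$.

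Let $r\in[r_i,r_{i+1}]$. Taking $s$ just above $r_{i+1}$ we find $2^{-i}\le C\ell(r)(q(r)+\ell(r))$. As $\ell(r)^2\le\nu_i2^{-i}$ and $\nu_i\le\tau$, it follows that
\begin{equation}\label{qlow}
2^{-i/2}\le C\sqrt{\nu_i}\,q(r),\qquad\ell(r)\le C\nu_iq(r).
\end{equation}
These constants depend only on $n,k,Q$. So \eqref{qstep} gives $q(2r)\le\frac34q(r)$ if $\tau$ is small.

Sum $\ell(r)/q(r)\le\sqrt{\nu_i2^{-i}}/q(r)$ over the radii $r=2^l\rho$ in $[r_i,r_{i+1})$. The upper bounds increase geometrically, so the sum is at most $C\nu_i$ by \eqref{qlow}. Multiplying the inequalities \eqref{qstep} now gives $rq(r)\le C\rho\exp(C\sum\nu_i)\le C\rho$. This is the first claim, and \eqref{qlow} gives the second.
\end{proof}

\subsection{Concentration on a small set}

We select scales as in Pliss' lemma \cite{Pli}. Call $l\in(i_0,i_0+L]$ \emph{steep} for $x\in G$ if
\[r_l(x)\le2^{2(l-i)/3}r_i(x)\qquad\text{for all }i_0\le i\le l.\]
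Starting from the largest one, we can cover the other indices by disjoint intervals $(i,l]$ on which $\log_2r_l-\log_2r_i>\frac23(l-i)$. By Lemma \ref{bounded} there are at most $\frac34L+C$ such indices. So some $l\ge i_0+L/10$ is steep on a set $G'\subset G$ with $\e(G')\ge cE$.

Apply Vitali's lemma to the $2^{3n-l}$-balls at the points of $G'$. One of them, $B$, of radius $R$, satisfies $\e(G'\cap5B)\ge c\,\e(B)$. Let $x\in G'\cap5B$. Since $B\subset\overline B_{6R}(x)$, we have $r_l(x)\ge R$. By \eqref{stop}, $\rho(x)/R\to0$ uniformly.

For large fixed $i$, the radius $r=r_{l-i}(x)$ satisfies $2^{-2i/3}R\le r\le R$. Hence
\[\e(\overline B_r(x))=2^{i-l}|B_r|\ge c\,2^{i/3}(r/R)^{n-1}\e(B).\]
By Vitali's lemma, $G'\cap5B$ is covered by at most $C(i)$ balls with $\sum(r/R)^{n-1}\le C2^{-i/3}$.

Rescale $B$ to the unit ball and divide all measures by $\e(B)$. Along a subsequence, $\e$, $\bS$ and $\e\res(G'\cap5B)$ converge in $B_{10}$ to $\e_\infty$, $\bS_\infty$ and $\mathbf g$. Here $0\ne\mathbf g\le\e_\infty$ and $\Hc^{n-1}(\spt\mathbf g)=0$. We use the following case of \cite[Theorem 1.3 and Section 3]{ADHR}.

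\smallskip
\emph{If $S$ is a divergence-free matrix-valued Radon measure and $Z$ is a Borel set with $\Hc^d(Z)=0$, then $dS/d|S|$ has rank less than $d$ at $|S|$-almost every point of $Z$.}
\smallskip

So at $\mathbf g$-almost every point the kernel of $d\bS_\infty/d\e_\infty$ contains a $2$-plane $N$. Fix such a Lebesgue point, at which $d\mathbf g/d\e_\infty>0$. There $\tr_N\bS_\infty$ has density zero. Thus for each $\eps>0$ there are open balls $B'\Subset B''$ with $\tr_N\bS_\infty(\overline{B''})<\eps\,\mathbf g(B')$.

By Besicovitch's theorem, for large $j$ some point of the rescaled set $G'$ in $B'$ satisfies $\kappa_N\le C\eps\,\e$ on all balls in $B''$ centred at it. A diagonal argument gives $x_j\in G'$ such that, in the original scale,
\begin{equation}\label{kzero}
\rho(x_j)^{-n}\kappa_N\big(B_{s\rho(x_j)}(x_j)\big)\to0\qquad\text{for every }s\ge1 .
\end{equation}

\subsection{The equality case}

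Rescale $B_{\rho(x_j)}(x_j)$ to $B_1$ and translate vertically. By \eqref{stop} and Lemma \ref{bounded}, a subsequence converges to a stationary varifold $V$ in $\R^{n+k}$. It has Euclidean mass growth, and $|y|\le h_0$ on its support for some $h_0>0$. By Lemma \ref{etob}, $\int b\,dV>0$. By \eqref{kzero}, $k_N=0$ almost everywhere and $\pi_\sharp(JV)=Q\Lc^n$.

Write $x=(t,z)\in P\times N$. Test stationarity with $\phi(z)^2\chi(t)y$, where $\phi$ has compact support and $\chi=\exp(-\sqrt{1+|t|^2}/h_0)$. By Lemma \ref{sign}, $|\nabla\phi|^2=J|D\phi|^2$. The term $y\cdot\nabla_{D\chi}y$ vanishes on planes containing $P$. On planes orthogonal to $N$ we have $b\ge2$, so this term is at most $\chi b/2$ in absolute value. The Cauchy--Schwarz inequality gives
\[\int\phi^2\chi b\,dV\le16h_0^2\int\chi J|D\phi|^2dV=16h_0^2Q\int_P\chi\,dt\int_N|D\phi|^2dz .\]
Logarithmic cut-offs in the plane $N$ make the right-hand side tend to $0$. So $b=0$ almost everywhere, a contradiction. This proves Theorem \ref{weak}.\qed

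\part{Thin necks}\label{partII}

Let $\Phi$ be the radial kernel of Lemma \ref{kernel}, and $\Phi_r=r^{-m}\Phi(\cdot/r)$. Set
\[\Theta(x,r)=\int\Phi_r(x'-x)\,d\e(x').\]
For the measure $\Hc^m\res P$, with $P$ an $m$-plane through $x$, this quantity equals $1$.

We record some facts about sequences $T_j$ over an open set $\Omega$ for which $\e_j/\delta_j\to\e_\infty$ and $\A_j/\delta_j\to\A_\infty$, with $\delta_j\to0$. On $\{M\e_j\le\lambda\}$, for $\lambda<1$, the measure $\e_j$ has Lebesgue density at most $\lambda$. So $\vartheta=Q$ and $b\le C\lambda$ there, and $|2\e_j-\bb_j|\le C\lambda\e_j$ by \eqref{alg}. Theorem \ref{weak} therefore gives
\begin{equation}\label{trace}
\tr\A_\infty=2\e_\infty.
\end{equation}
By \eqref{trace} and \eqref{inner} for radial fields,
\begin{equation}\label{mono}
r^{-m}\e_\infty(B_r)-s^{-m}\e_\infty(B_s)=\int_{B_r\setminus B_s}|x|^{-n}\,d\A_\infty(x,x),
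\end{equation}
and likewise about other centres. So $\Theta_\infty(x,r)$ is non-decreasing in $r$. We denote its limit as $r\to0$ by $\theta(x)$.

\begin{lem}\label{split}
Suppose also that $\Omega$ is connected, and that each of its points has a neighbourhood over which $T_j$ splits for all large $j$. Then $\e_\infty\ll\Lc^n$. Along a subsequence there are smooth maps $v_j:\R^k\to\R^k$ with the following property. For compact $K\subset\Omega$ and large $j$, near $\spt T_j\cap\pi^{-1}(K)$ the map $v_j(y)-y$ takes at most $Q$ values and $|v_j|\le C_K\sqrt{\delta_j}$.
\end{lem}

\begin{proof}
The first claim follows from Theorem \ref{excess} for the pieces. By Theorem \ref{height} for the pieces and a chain of balls, all fibres over $K$ lie within $C_K\sqrt{\delta_j}$ of $Q$ points $y_j^i$ that do not depend on $K$. After passing to a subsequence and discarding some of these points, $|y^i_j-y_j^{l}|/\sqrt{\delta_j}\to\infty$ for $i\ne l$. Take $v_j=y-y^i_j$ near $y_j^i$.
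\end{proof}

\section{Proof of Theorem \ref{neck}}

\subsection{Choice of an extremal ball}

For a $2$-plane $N$ with projection $\Pi_N$, put
\begin{gather*}
\Theta^*(x,r,N)=\max_{v\in N,\,|v|\le r}\Theta(x+v,r),\qquad W(x,r,N)=r^{-n}\int_{B_{10r}(x)}|\Pi_N(x'-x)|^2d\e(x'),\\
F=\Theta^*+\beta W .
\end{gather*}
Let $\Lambda=2\Hc^m(B_{20}^m)$. The constant $\beta=\beta(n)>0$ is fixed in Section \ref{compare}. Then $r_0$ is fixed, in terms of $n$ and $\beta$, in Lemma \ref{flat}.

Suppose the theorem fails for a sequence $T_j$ with $E_j\to0$ and $h_j(B_1)^2/E_j\to\infty$. Given $\eta=\eta_j>0$, call $(x,r,N)$ \emph{thin} if $B_{20r}(x)\subset B_{20}$, the current does not split over $B_{r_0r}(x)$, and
\[0<h(x,r)\le r,\qquad r^{-m}\e(B_{20r}(x))\le\Lambda\eta\,h(x,r)^2,\qquad F(x,r,N)\le\eta\,h(x,r)^2 .\]
By Lemma \ref{linked} we can choose $\eta_j\to0$ so that $(0,1,N)$ is thin. Take a thin triple for which $h(x,r)^2/r^2$ is at least half its supremum over thin triples. After rescaling and rotating, it is $(0,1,N)$ with $N$ fixed. Write
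\[x=(t,z)\in P\times N,\qquad h=h(0,1),\qquad\delta=\eta h^2 .\]

Since $\e(B_{20})\le\Lambda\delta\to0$, Lemma \ref{linked} gives $h(B_{15})\to0$. Lemma \ref{step} gives $|h(x,s)-h|\le C(s)\sqrt\delta=o(h)$ for $x\in B_{10}$ and $s\le2$. So there are $s_j^*\to0$ such that $h/s_j^*\to0$, and $h(x,s)/h\to1$ uniformly for $x\in B_{10}$ and $s_j^*\le s\le2$. By the choice of the triple, for large $j$,
\begin{equation}\label{extremal}
\text{no triple $(x,s,N')$ with $x\in B_{10}$ and $s_j^*\le s\le\tfrac12$ is thin.}
\end{equation}
Pass to a subsequence with $\e/\delta\to\e_\infty$ and $\A/\delta\to\A_\infty$.

\subsection{Concentration on a plane}

\begin{lem}\label{density}
There is $x_*\in\overline B_{r_0}$ with $\theta(x_*)\ge1$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $x\in B_{10}$ and $\theta(x)=0$. For small fixed $s$ and large $j$, the triple $(x,s,N)$ satisfies the three inequalities in the definition of thinness. By \eqref{extremal}, $T_j$ splits near $x$.

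Suppose that $\theta=0$ on $\overline B_{r_0}$. By Lemma \ref{split}, the heights over this ball lie in $Q$ balls of radius $C\sqrt\delta=o(h)$. Since $h(0,r_0/2)/h\to1$, \eqref{degree} shows that $T_j$ splits over $B_{r_0}$, which is false. So $\theta(x_*)>0$ for some $x_*\in\overline B_{r_0}$.

\emph{Step 2.} Suppose that $\theta(x_*)<1$. Consider the tangents to $(\e_\infty,\A_\infty)$ at $x_*$, with the scaling $r^{-m}$, and their iterated tangents. By a diagonal argument, each is a limit of rescalings of $(\e/\delta,\A/\delta)$ at scales $s_j\to0$ with $s_j/s_j^*\to\infty$. Thus the rescaled currents also split near every point of density zero.

By \eqref{mono}, such a tangent $(\e',\A')$ has $\A'x=0$. Then \eqref{inner} for fields $\phi(x)x$ shows that $\e'$ is homogeneous of degree $m$. In particular its density is maximal at $0$. By \eqref{inner}, $\e'$ is invariant along $L=\{v:\A'v=0\}$.

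Among the tangents with density in $(0,1)$ at the origin, choose one with $\dim L$ maximal. Homogeneity forces $\dim L\le m$. Every point $x\notin L$ has density zero, because a tangent there annihilates both $L$ and $x$. So Lemma \ref{split} applies in $\R^n\setminus L$.

Use \eqref{outer} with the maps $v_j$ and with $\phi=\chi(\Pi_Lx)\psi(\dist(x,L))$ supported away from $L$. Since $\A'D\phi=0$, \eqref{alg} and the Cauchy--Schwarz inequality give $\int\phi\,d\e'=0$. So $\e'$ is carried by $L$. Hence $\dim L=m$ and $\e'=\theta'\Hc^m\res L$ with $0<\theta'<1$.

The corresponding triples $(x_j,s_j,L^\perp)$ are thin for large $j$. Indeed $F/\delta\to\theta'<1$, the mass bound holds by the choice of $\Lambda$, and splitting is excluded by Lemma \ref{split} because $\e'$ is singular. This contradicts \eqref{extremal}.
\end{proof}

Test \eqref{inner} with $\phi^2z$, where $\phi$ is a radial cut-off, so that $|D_z\phi|\le C|z|$. With $W=W(0,1,N)$, Lemma \ref{sign} gives $\int\phi^2d\kappa_N\le CW+C(W\int\phi^2d\kappa_N)^{1/2}$. Therefore
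\begin{equation}\label{cacc}
\kappa_N(B_9)\le CW,
\end{equation}
with $C=C(n)$. The same holds for the limit measures, for which $\kappa_N=\tr_P\A_\infty$ by \eqref{trace}.

In particular, if the limit has $W=0$, then $\A_\infty$ annihilates $P$. In that case \eqref{inner} shows that $\e_\infty$ is a constant multiple of $\Hc^m\res P$ in $B_9$.

\begin{lem}\label{flat}
If $r_0$ is small, then $W(0,1,N)=o(\delta)$ and $\e_\infty=\Hc^m\res P$ in $B_9$.
\end{lem}

\begin{proof}
In this proof $\Theta(x)$, $\Theta^*$ and $W$ refer to $\e_\infty$ at radius $1$. By \eqref{inner}, \eqref{cacc} and Lemma \ref{sign}, $|D_t\Theta(t,z)|\le C(W+|z|^2)$ in $B_1$. Writing $x_*=(t_*,z_*)$, we get
\[1\le\Theta(x_*)\le\Theta(0,z_*)+Cr_0(W+|z_*|^2).\]
We claim that
\begin{equation}\label{claim}
1\le\Theta^*+Cr_0W.
\end{equation}
This is clear if $W\ge r_0^2$.

Let $W<r_0^2$. If $r_0$ is small, compactness shows that $\e_\infty$ is weakly close in $B_9$ to $\theta'\Hc^m\res P$ for some $\theta'\in[1,C]$. So $\Theta(0,\cdot)$ is uniformly concave on $B_{r_0}$. As $|D_z\Theta(0)|\le C\sqrt W$, it follows that $\Theta(0,z_*)\le\Theta^*+CW-c|z_*|^2$. Combine this inequality, with weight $Cr_0/c$, with $\Theta(0,z_*)\le\Theta^*$. This gives \eqref{claim}.

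Choose $r_0$ so that $Cr_0\le\beta/2$ in \eqref{claim}. Thinness gives $\Theta^*+\beta\limsup W_j/\delta_j\le1$, and $W\le\liminf W_j/\delta_j$. Hence $W_j/\delta_j\to0$ and $\Theta^*=1$.
\end{proof}

\subsection{The deviation from the plane}

Put $\eps=W(0,1,N)$ and $\alpha=\sqrt{\eps/\delta}\to0$. By \eqref{alg}, $\tr_PA\le k_N+Cb^2$. Use \eqref{outer} with $v=y-y_0$, where $y_0$ is a height attained over $B_1$. With \eqref{cacc} we obtain, for fixed $\phi\in C^\infty_c(B_2)$,
\begin{equation}\label{flux}
\int\phi\,d\bb\le Ch\int|D_z\phi|\,d\bt+Ch\sqrt\eps\,\|D_t\phi\|_{L^2(\|T\|)}+o(\delta).
\end{equation}
A radial $\phi$ gives $\delta\le Ch\sqrt\eps$. So $\eps>0$, and we may assume that the limit
\[f=\lim\frac\delta{h\sqrt\eps}\in[0,\infty)\]
exists. It measures the flux through the neck. We will prove both $f>0$ and $f=0$.

Fix a cut-off $\zeta(z)$, supported in $\{|z|<3\}$ and equal to $1$ on $\{|z|\le2\}$. By the Cauchy--Schwarz inequality, along a subsequence $z\e/(\alpha\delta)\to w\,\Hc^m\res P$ in $B_9$, with $w\in L^2(P;N)$.

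Let $e\in P$, $e'\in N$, and let $\phi(t)$ be supported in $\{|t|<8\}$. Test \eqref{inner} with $\phi\zeta(z\cdot e')e$ and divide by $\alpha\delta$. The terms containing $D\zeta$ are $O(\alpha)$. Those containing $\A_{PP}$ tend to $0$, because $\tr_P\A=o(\delta)$. Hence $\zeta\A(e,e')/(\alpha\delta)\to-\partial_ew\cdot e'$ as distributions in $t$. Testing with $\phi\zeta e'$ now shows that $w$ is harmonic in $\{|t|<8\}$.

Put $\tilde z=z-\alpha w(t)$. Along a subsequence, in $B_7$,
\begin{equation}\label{limits}
\frac\e\delta\to\Hc^m\res P,\qquad\frac{\tilde z\,\e}{\alpha\delta}\to0,\qquad\frac{|\tilde z|^2\e}\eps\to\mu,\qquad\frac{\bS_{NN}}\delta\to0,
\end{equation}
for a finite measure $\mu$. For the last assertion, the limit of $\bS/\delta$ is carried by $P$, and we test it with $\phi(x)(z\cdot e')e''$ for $e',e''\in N$.

\subsection{Comparison with smaller balls}\label{compare}

We use the notation of Lemma \ref{kernel}, and set $G(\rho)=\int g_\rho\,d\mu$.

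\begin{lem}\label{growth}
We have $f>0$, and $\mu(\{|t|\le\frac34,\ |z|\le s\})\le Cs^2|\log s|^2$ for small $s$.
\end{lem}

\begin{proof}
Fix a dyadic $\rho\le\frac14$. For $|t_0|\le1$, let $x_0=(t_0,\alpha w(t_0))$, and let $N_0$ be the normal plane at $x_0$ to the graph of $\alpha w$.

By Lemmas \ref{split} and \ref{flat}, for large $j$ the triples $(x_0,\rho,N_0)$ satisfy every condition for thinness other than the bound on $F$. So that bound fails, by \eqref{extremal}. Averaging over $t_0$,
\begin{equation}\label{master}
F(0,1,N)-\int F(x_0,\rho,N_0)\,d\sigma_\rho\le\frac{2\delta}h\int\big(h-h(x_0,\rho)\big)^+d\sigma_\rho .
\end{equation}
We divide by $\eps$ and let $j\to\infty$. Until the last paragraph of the proof, the constants in the estimates of $\Theta^*$ and $W$ depend only on $n$.

\emph{The terms $\Theta^*$.} Let $\bar\Theta_\rho(t_0)=\int\zeta(z)\Phi_\rho(t-t_0,0)\,d\e$. By the choice of kernel,
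\begin{equation}\label{exact}
\int\bar\Theta_\rho\,d\sigma_\rho=\bar\Theta_1(0).
\end{equation}
For $c=(t_0,\alpha u)$ with $u$ bounded, we have
\[\bar\Theta_\rho(t_0)-\Theta(c,\rho)=\int\zeta\,\Gamma_\rho(x-c)\,\big|\tilde z+\alpha(w(t)-u)\big|^2d\e .\]
Expanding the square and using \eqref{limits},
\begin{equation}\label{expand}
\frac{\bar\Theta_\rho(t_0)-\Theta(c,\rho)}\eps\to\int\zeta\,\Gamma_\rho(t-t_0,z)\,d\mu+\int_P\Gamma_\rho(t-t_0,0)|w-u|^2dt .
\end{equation}
By the mean value property, the last integral is smallest at $u=w(t_0)$, where it equals $V_\rho(t_0)$.

On the disc that defines $\Theta^*(x_0,\rho,N_0)$, the function $\Theta(\cdot,\rho)/\delta$ converges in $C^2$ to a function with a unique, non-degenerate maximum at the centre. Its gradient along the disc at the centre is $O(\alpha)$. So the maximum point is within $O(\alpha)$ of $x_0$, and its $t$-coordinate is $t_0+O(\alpha^2)$. Since $D\bar\Theta_\rho=o(\delta)$, this shift changes $\bar\Theta_\rho$ by $o(\eps)$.

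Apply \eqref{expand} at these maximum points, and also at radius $1$ with centre $(0,\alpha w(0))$. By \eqref{exact} and Fatou's lemma,
\begin{align*}
&\liminf_j\frac1\eps\Big(\Theta^*(0,1,N)-\int\Theta^*(x_0,\rho,N_0)\,d\sigma_\rho\Big)\\
&\qquad\ge\int\zeta\,(\sigma_\rho*\Gamma_\rho-\Gamma_1)\,d\mu+\int V_\rho\,d\sigma_\rho-V_1(0)\ \ge\ c_1G(\rho)-o_\rho(1).
\end{align*}
The last step uses Lemma \ref{kernel}(a),(c), and $o_\rho(1)$ tends to $0$ with $\rho$.

\emph{The terms $W$.} For $\rho\le s\le\frac12$, we have $|\Pi_{N_0}(x-x_0)|\le|\tilde z|+C\alpha s^2$ on $B_{10s}(x_0)$. Thus
\[\limsup_jW(x_0,s,N_0)/\eps\le2s^{-n}\mu(B_{11s}(t_0,0))+Cs^2.\]
By Lemma \ref{kernel}(b),
\begin{equation}\label{Wavg}
\limsup_j\frac1\eps\int W(x_0,s,N_0)\,d\sigma_\rho\le C_1G(s)+C .
\end{equation}
For $s=\rho$ the last constant can be replaced by $o_\rho(1)$. We fix $\beta=c_1/(2C_1)$.

\emph{The heights.} Apply Lemma \ref{step} to pass from $B_1$ to $B_{1/2}(x_0)$, and then at each dyadic radius down to $\rho$. With the Cauchy--Schwarz inequality this gives
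\[h-h(x_0,\rho)\le C\sqrt\eps+C\sum_{\rho\le s\le1/2}\sqrt{W(x_0,s,N_0)}+C(\rho)h\delta ,\]
where $s$ is dyadic and $h\delta=o(\sqrt\eps)$.

Since $W(0,1,N)=\eps$, inequality \eqref{master} becomes
\[\beta+\frac{c_1}2G(\rho)\le o_\rho(1)+Cf\sum_{\rho\le s\le1/2}\sqrt{1+G(s)} .\]
If $f=0$, letting $\rho\to0$ gives $\beta\le0$. So $f>0$. Also $G(s)\le G(\rho)$ for $s\ge\rho$, whence $G(\rho)\le C|\log\rho|^2$. This is the bound on $\mu$.
\end{proof}

\subsection{A Pohozaev inequality and conclusion}

In $\Omega=B_7\setminus P$ the measures $\e/\eps$ are locally bounded. Let $\e/\eps\to\bar\e$ and $\A/\eps\to\bar\A$ there. Then $\mu=|z|^2\bar\e$ in $\Omega$, and $\tr\bar\A=2\bar\e$ by \eqref{trace}. Write $\bar\A_{rr}$ for the component in the direction $z/|z|$.

Fix a non-zero $\chi\ge0$ in $C_c^\infty(\{|t|<\frac12\})$. Fix a smooth non-increasing $\phi$ with $\phi=1$ on $[0,\frac12]$ and $\phi=0$ on $[1,\infty)$, and let $\psi(r)=-r\phi'(r)$. For $s=e^{-\tau}$ put $\psi_\tau=\psi(|z|/s)$ and
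\[I(\tau)=\int\chi\psi_\tau\,d\bar\e .\]
By Lemma \ref{growth}, $I(\tau)\le C\tau^2$ for large $\tau$.

\begin{lem}\label{poho}
For large $\tau$ we have $\int\chi\psi_\tau\,d\bar\A_{rr}\le I(\tau)+C\tau e^{-\tau}$.
\end{lem}

\begin{proof}
Let $\xi=D(|\tilde z|^2/2)=(-\alpha Dw^T\tilde z,\tilde z)$ and $\tilde\phi=\phi(|\tilde z|/s)$. Test \eqref{inner} with $\chi\tilde\phi\,\xi$. If $N(t)$ is the normal plane to the graph of $\alpha w$, then
\[D\xi=\Pi_{N(t)}+\alpha^2Dw\,Dw^T+O(\alpha^3+\alpha|\tilde z|),\]
where the second term acts on $N$.

The first term makes a non-negative contribution, by Lemma \ref{sign}. The second contributes $o(\eps)$ by \eqref{limits}, and so does the term $O(\alpha^3)$.

The term $O(\alpha|\tilde z|)$ and the terms containing $D\chi$ are bounded by a multiple of the integral of $|\tilde z|\,(\alpha\e+|\A_{NP}|)$ over $\spt(\chi\tilde\phi)$. By Lemma \ref{sign}, \eqref{cacc} and Lemma \ref{growth}, this is at most
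\[C\sqrt\eps\,\Big(\int_{\spt(\chi\tilde\phi)}|\tilde z|^2d\e\Big)^{1/2}\le\eps\,(C\tau e^{-\tau}+o(1)).\]

Finally, the term containing $D\tilde\phi$ is supported away from $P$. Divided by $\eps$, it tends to $\int\chi\psi_\tau\,d(\bar\A_{rr}-\bar\e)$.
\end{proof}

By Step 1 of Lemma \ref{density}, the currents split near each point of $\Omega$. Apply Lemma \ref{split} with $\eps$ in place of $\delta$. Along a subsequence, $\pi_\sharp(|v_j|^2\|T\|)/\eps$ converges in $\Omega$ to a locally bounded function $u\ge0$.

Stationarity for the horizontal fields $|v_j|^2X$, with $X\in C_c^\infty(\Omega;\R^n)$, gives
\begin{equation}\label{ueq}
\int u\dv X=-2\lim\frac1\eps\int v_j\cdot\nabla_Xy\,d\|T\| .
\end{equation}
Taking $X$ to be a gradient and using \eqref{outer}, we get $\Delta u=4\bar\e$.

Define $Y(\tau)=\int\chi\psi_\tau|z|^{-2}u\,dx$. Since $z$ is two-dimensional,
\[Y'=\int u\dv\Big(\chi\psi_\tau\frac z{|z|^2}\Big),\qquad Y''=\int u\,\chi\Delta_z\psi_\tau=4I-\int u\,\psi_\tau\Delta\chi .\]
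By \eqref{ueq} and \eqref{alg},
\begin{equation}\label{CS}
(Y')^2\le4Y\int\chi\psi_\tau\,d\bar\A_{rr}.
\end{equation}
In particular $|(\sqrt Y)'|\le C\tau$, and so $Y\le C\tau^4$. The same bound holds for a slightly wider cut-off than $\chi$. Hence $Y''=4I+O(e^{-\tau})$.

Lemma \ref{poho} and \eqref{CS} now give $(Y')^2\le Y(Y''+Ce^{-\tau/2})$. Since also $Y''\ge-Ce^{-\tau}$,
\[\big(\log(1+Y)\big)''\ge-Ce^{-\tau/2}.\]
So $\log(1+Y)+4Ce^{-\tau/2}$ is convex and of order $o(\tau)$, hence non-increasing. Thus $Y$ is bounded. As $Y''=4I+o(1)$, this forces $\liminf_{\tau\to\infty}I(\tau)=0$.

Finally, use \eqref{flux} with the test function $\chi(t)\phi(|z|/s)$. Divide by $h\sqrt\eps$, apply the Cauchy--Schwarz inequality, and let $j\to\infty$. We obtain
\[2f\int_P\chi\le C\sqrt{I(\tau)}+Ce^{-\tau}.\]
Therefore $f=0$, contrary to Lemma \ref{growth}. This proves Theorem \ref{neck}.\qed

\begin{rem}
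The ends of a two-dimensional catenoid have purely radial energy, so $\bar\A_{rr}=2\bar\e$ and Lemma \ref{poho} fails. The reason is that the hole in the projection gives a negative contribution to $\kappa_N$.
\end{rem}

\section{Proof of Theorems \ref{approx}, \ref{excess}, \ref{height} and of Corollary \ref{bernstein}}

\begin{proof}[Proof of Theorem \ref{height}]
Let $n\ge3$, $r=\frac1{10}$ and $x\in\overline B_1$. If $T$ splits over $B_{r_0r}(x)$, apply the inductive hypothesis to the pieces. Otherwise apply Theorem \ref{neck} in $B_{20r}(x)$. In both cases the fibres over $B_{r_0r/4}(x)$ are within Hausdorff distance $C\sqrt E$ of one set of at most $Q$ points. A bounded number of these balls cover the connected set $\overline B_1$, and the claim follows.

For $n=2$, apply this result to $T\times\llbracket\R\rrbracket$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{excess}]
We iterate over level sets, as in Gehring's lemma \cite{Geh}. Let $C_0E\le\lambda\le\lambda_0$, with $C_0$ large and $\lambda_0$ small. Let $B$ be the $\lambda$-ball at a point of $B_2\cap\{M\e>\lambda\}$, and let $r$ be its radius.

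By Theorem \ref{height} in $16B$, the heights over $4B$ lie in at most $Q$ disjoint closed balls of radius at most $Cr\sqrt\lambda$. So \eqref{outer} applies with $|v|\le Cr\sqrt\lambda$. Together with Lemma \ref{etob}, it gives
\[\lambda|B|=\e(B)\le C\bb(3B)\le C\sqrt\lambda\,\bt(4B).\]
Let $Z=\{M\e\le L\lambda\}$. By \eqref{stop} and the Cauchy--Schwarz inequality,
\[\bt(4B)\le C\big(\lambda(L^{-1}+\lambda)\big)^{1/2}|B|+C\big(|B|\,\e(4B\cap Z)\big)^{1/2}.\]
Fixing $L$ large and $\lambda_0$ small, we get $\e(20B)\le C\e(4B\cap Z)$. Moreover $M\e>6^{-n}\lambda$ on $4B$.

Put $a(\lambda,R)=\e(B_R\cap\{M\e>\lambda\})$ and $R'=R+C(E/\lambda)^{1/n}$. For $R\le2$, Vitali's lemma applied to the balls $4B$ yields
\[a(L\lambda,R)\le C\big(a(6^{-n}\lambda,R')-a(L\lambda,R)\big).\]
Thus $a(L\lambda,R)\le\frac C{C+1}\,a(6^{-n}\lambda,R')$. Along a geometric sequence of levels starting at $C_0E$, the losses of radius add up to less than $\frac12$. So for some $\gamma_0\in(0,1)$,
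\begin{equation}\label{levels}
a(\lambda,\tfrac32)\le CE(E/\lambda)^{\gamma_0}\qquad\text{for }0<\lambda\le\lambda_0 .
\end{equation}
Now $\e(U)\le\lambda|U|+a(\lambda,1)$. Choose $\lambda=\min\{\lambda_0,E|U|^{-1/2}\}$.
\end{proof}

This closes the induction on $Q$.

\begin{proof}[Proof of Theorem \ref{approx}]
Let $\lambda=E^{\gamma_0/4}$ and $K=B_1\cap\{M\e\le\lambda\}$. We use \cite[Proposition 2.2]{DS}, which applies to any integral current of degree $Q$ without boundary in the cylinder. For $CE<\lambda<1/C$, it gives a $Q$-valued map $u$ with $\mathrm{Lip}(u)\le C\sqrt\lambda$ whose graph equals $T$ over $K$.

By Vitali's lemma, \eqref{stop} and \eqref{levels},
\[\lambda|B_1\setminus K|+\e(B_1\setminus K)\le Ca(6^{-n}\lambda,\tfrac32)\le CE^{1+3\gamma_0/4}.\]
This bounds the measure of $B_1\setminus K$, and the mass, the excess and the Dirichlet energy over it, by $CE^{1+\gamma_0/2}$. On $K$, Taylor expansion of the area integrand shows that $\e$ and $\frac12|Du|^2\Lc^n$ differ by at most $C\lambda\e$.
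\end{proof}

\begin{proof}[Proof of Corollary \ref{bernstein}]
Taking a product with a line, we may assume $n\ge3$. We claim that there is $c>0$ such that $\e(B_1)\le(1-c)8^{-m}\e(B_8)$ whenever $\e(B_8)\le c$.

Otherwise, normalise a sequence of counterexamples by $\delta_j=\e_j(B_8)\to0$. The limit has $\e_\infty(\overline B_1)>0$, and $\A_\infty x=0$ in $B_8\setminus\overline B_1$ by \eqref{mono}. By Theorem \ref{height}, we may use \eqref{outer} in $B_2$ with $|v|\le C\sqrt{\delta_j}$. A radial cut-off that equals $1$ on $B_{3/2}$ then gives $\e_\infty(B_{3/2})=0$, a contradiction.

For $T$ as in the corollary, the claim applies at all large scales. Unless $\e=0$, it follows that $R^{-m}\e(B_R)\ge c'R^{2\gamma}$ for large $R$, with $\gamma=\gamma(n,k,Q)>0$ and $c'>0$. On the other hand, Lemma \ref{etob} and \eqref{outer} with $v=y$ give $R^{-m}\e(B_R)=o(R^{2\gamma})$. So $\e=0$, and $T$ is a sum of horizontal planes.
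\end{proof}

\appendix
\section{An elementary lemma}

Write $\R^n=P\times N$ with $\dim P=m\ge1$. Convolutions are in the variable $t\in P$.

\begin{lem}\label{kernel}
There is a smooth radial non-increasing function $\Phi\ge0$ on $\R^n$, positive exactly in $B_1$, with $\int_P\Phi=1$ and with the following properties. For dyadic $\rho\le\frac12$ there is a probability density $\sigma_\rho$ on $P\cap B_1$ such that $\sigma_\rho*\Phi_\rho=\Phi$ on $P$. Set
\[\Gamma_\rho(t,z)=\frac{\Phi_\rho(t,0)-\Phi_\rho(t,z)}{|z|^2},\qquad g_\rho=\frac\Phi{\rho^2+|z|^2}.\]
There are constants $c,C>0$ depending on $n$, and uniformly bounded functions $R_\rho$ tending pointwise to $0$ as $\rho\to0$, such that:
\begin{itemize}
\item[(a)] $\sigma_\rho*\Gamma_\rho-\Gamma_1\ge cg_\rho-R_\rho$.
\item[(b)] $s^{-n}\sigma_\rho(B_{11s}(x))\le Cg_s(x)+C$ for $\rho\le s\le\frac12$. When $s=\rho$, the last constant can be replaced by $R_\rho(x)$.
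\item[(c)] If $w$ is harmonic near $P\cap\overline B_2$ and $V_\rho(t_0)=\int_P\Gamma_\rho(t-t_0,0)|w(t)-w(t_0)|^2dt$, then $\lim_{\rho\to0}\int V_\rho\,d\sigma_\rho\ge V_1(0)$.
\end{itemize}
\end{lem}

\begin{proof}
Take a smooth radial non-increasing probability density $p$ on $P$, positive exactly in $B_{1/2}$, and let $p_s=s^{-m}p(\cdot/s)$. On $P$ set
\[\Phi=p_1*p_{1/2}*p_{1/4}*\cdots,\qquad\sigma_\rho=p_1*\cdots*p_{2\rho}.\]
Then $\sigma_\rho\to\Phi$ smoothly, and $\Phi(t)=\varphi(|t|^2)$ with $\varphi$ smooth and non-increasing. Extend $\Phi$ to $\R^n$ as $\varphi(|x|^2)$. Then
\[\Gamma_\rho(t,z)=-\rho^{-n}\int_0^1\varphi'\Big(\frac{|t|^2+a|z|^2}{\rho^2}\Big)\,da .\]
So $\Gamma_\rho$ is smooth, non-negative and radial in $t$, and $\int_P\Gamma_\rho(t,z)\,dt$ is comparable to $\rho^{-2}$ for $|z|\le\rho$.

Let
\[\omega_\rho(t,z)=1_{\{|z|\le11\rho\}}\sup_{|t'-t|\le11\rho}\big(|D^2\sigma_\rho(t')|+|\varphi'(|t'|^2)|\big).\]
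For $|z|\le11\rho$, Taylor's formula shows that each radial average of $\sigma_\rho$ in $B_{11\rho}(t)$ equals $\Phi(t,z)+O(\rho^2\omega_\rho)$. Also $\Gamma_1\le\omega_\rho$ there. For $|z|\ge\rho$, the left-hand side of (a) equals $\Phi/|z|^2$. This proves (a), and (b) for $s=\rho$, with $C\omega_\rho$ in place of $R_\rho$.

After changing $c$ and $C$, we may take $R_\rho=(C\omega_\rho-\frac c2g_\rho)^+$. This tends to $0$ pointwise, because $g_\rho\to\infty$ on $P\cap B_1$ and $\omega_\rho\to0$ elsewhere. The same expansion at scale $s$ gives the rest of (b).

For (c), integration by parts gives $-\int_P\varphi'(|t|^2)|t|^2dt=m/2$. Hence $V_\rho\to\frac12|Dw|^2$ uniformly on $P\cap B_1$. Assuming $w(0)=0$,
\[\frac12\int_P\Phi|Dw|^2=-\int_P\varphi'(|t|^2)\,w\cdot(t\cdot D)w\ge-\int_P\varphi'(|t|^2)|w|^2=V_1(0).\]
The inequality follows by expanding $w$ in homogeneous harmonic polynomials, all of degree at least $1$.
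\end{proof}

\end{document}
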